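\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\ci}{{\rm i}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\re}{{\rm Re\,}}
\newcommand{\vep}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\cf}[1]{{\bf 1}_{\{#1\}}}
\newcommand{\wick}[1]{[\![#1]\!]}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\sL}{{\mathsf L}}
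\newcommand{\sK}{{\mathsf K}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\tG}{\widetilde\Gamma}

\title{Kinetic theory of the discrete nonlinear Schr\"odinger equation\\ in the presence of a condensate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the defocusing nonlinear Schr\"odinger equation on a periodic three-dimensional lattice, with initial data drawn from the canonical Gibbs measure. The density $\rho$ is taken to infinity with the Bogoliubov dispersion relation held fixed, so that most of the mass lies in the condensate. The side of the lattice may be anything between a power of $\rho$ and the exponential of a small power of $\rho$. We prove that the predictions of three-wave kinetic theory hold at times $\tau\rho$, for every $\tau$. Bogoliubov phonons decay exponentially at the Landau--Beliaev rate, and the fluctuations of their energies follow the linearized three-wave kinetic equation. The same equation determines the spreading of the phase of the condensate. The dynamics is Hamiltonian and has no added noise. The proof constructs an approximate resolvent of the Liouville operator from a cascade of decaying phonons. Its error is controlled by an a priori bound which loses only a power of $\ln\rho$.
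\end{abstract}

\section{Introduction}

The spherical model of Berlin and Kac \cite{BK}, when its spins are complex, describes an ideal gas of classical waves with a fixed total mass. In three dimensions this gas condenses. Lukkarinen \cite{Luk} proved, for a large class of dispersion relations, that above the critical density the field separates into a few condensate modes and an independent massless Gaussian field; see also \cite{AK,KR}. One of his motivations was dynamical. The spherical measure is the weak coupling limit of an invariant measure of the discrete nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
 \ci\partial_t\psi_x=\sum_{x'\sim x}(\psi_x-\psi_{x'})+\lambda|\psi_x|^2\psi_x\,,\qquad \lambda>0\,,
\end{equation}
and he proposed his result as a first step towards a kinetic theory of such waves when a condensate is present.

Physicists have a definite picture of this theory. The excitations of a condensate are Bogoliubov phonons, with a sound-like dispersion relation. The condensate can act as one of the four waves in a collision, so one phonon can split into two, and two can merge into one. These processes give the phonons a finite lifetime, known as Beliaev and Landau damping \cite{Bel,HM}. They also lead to a three-wave kinetic equation for the occupation numbers \cite{DNPZ}, of the type familiar from anharmonic crystals \cite{Spohn}. The fluctuations of the occupation numbers in turn shift the frequency of the condensate, and thereby limit its coherence time \cite{SCW}.

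Here we derive all three predictions from \eqref{eq:nls} in three dimensions. The initial data are distributed according to
\begin{equation}\label{eq:gibbs}
 \mu_\rho[\rmd\psi]=\frac1Z\exp\Bigl(-\sum_{\mean{x,x'}}|\psi_x-\psi_{x'}|^2-\frac\lambda2\sum_x|\psi_x|^4\Bigr)\,
 \delta\Bigl(\sum_x|\psi_x|^2-\rho V\Bigr)\prod_x[\rmd\psi_x^*\rmd\psi_x]\,,
\end{equation}
where $V$ is the number of sites. For $\lambda=0$ this is the nearest neighbour case of the measure in \cite{Luk}. We let $\rho\to\infty$ with $g=\lambda\rho$ fixed. After rescaling the field, this is the low temperature limit at a fixed density and coupling. The kinetic time scale is $t=\tau\rho$, and our results hold for all $\tau$.

The closest earlier result is due to Lukkarinen and Spohn \cite{LS}. They proved exponential damping of the equilibrium covariance of \eqref{eq:nls} for $d\ge4$ and short kinetic times. Their Gibbs measure is assumed to have summable cumulants, which excludes a condensate. The method has been adapted to fermions in \cite{MNST}. Deng and Hani \cite{DH1,DH2} derived the nonlinear four-wave kinetic equation in the continuum, also for long times, for random initial data without a condensate. A three-wave equation is obtained in \cite{ST} for a lattice equation with noise. For hard spheres in equilibrium, the linearized Boltzmann equation is derived for all kinetic times in \cite{BGSS}. For the Bose gas, the Beliaev and Landau rates are computed from the golden rule in \cite{DLN,DP}. We know of no earlier derivation of phonon damping, or of a kinetic equation, from the dynamics of a condensate in equilibrium at a positive temperature.

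The condensate causes several difficulties. The measure \eqref{eq:gibbs} is massless and its energy is not convex. The dispersion relation has a conical singularity. The available bound on the collision frequency diverges logarithmically, so even a branching process of decaying phonons is not obviously free of explosions.

Our technique avoids a classification of Feynman diagrams. We follow the descendants of a phonon under repeated decays, and collect them into one polynomial in the field. A single commutator identity shows that two descendants rarely meet again. A Lyapunov function shows that their number rarely becomes large. The polynomial therefore solves the resolvent equation of the Liouville operator approximately. To conclude, we prove that on polynomials of moderate degree the true resolvent is bounded by the free one, up to logarithms.

Several ingredients are borrowed. Stationarity is used to bound remainders as in \cite{LS}. Wick polynomials of a non-Gaussian measure were brought to kinetic theory in \cite{LM}. Resolvent equations in Fock space are a standard tool for stochastic dynamics \cite{LQSY,CGT}, and our weighted norms are analogues of those in \cite{Bou}.

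Two cases are not covered. We do not take the volume to infinity before $\rho$, although the volume may be almost exponentially larger than the cube of the mean free path. We also do not treat the limit $\lambda\to0$ at a fixed supercritical $\rho$, where four-wave collisions would compete with three-wave collisions.

The results are stated in Sec.~\ref{sec:results}. In Sec.~\ref{sec:convex} we replace \eqref{eq:gibbs} by a log-concave measure, and in Sec.~\ref{sec:wick} we prove the resolvent bound. The cascade is studied in Sec.~\ref{sec:cascade}, and the main results are deduced in Sec.~\ref{sec:proofs}. Two estimates on the dispersion relation are proved in Sec.~\ref{sec:osc}.

\section{Kinetic limit in the condensed phase}\label{sec:results}

\subsection{Notations and definition of the phonon variables}

Let $L$ be even, $\Lambda=(\Z/L\Z)^3$, $V=L^3$, and $\Lambda^*=\frac{2\pi}L\Lambda\subset\T^3=(\R/2\pi\Z)^3$. The measure $\rmd k$ on $\T^3$ has total mass one, $|k|$ is the distance to the origin, and $\int_{\Lambda^*}\rmd k=V^{-1}\sum_{k\ne0}$. We use the unitary transform $\hat f(k)=V^{-1/2}\sum_xf_x\rme^{-\ci k\cdot x}$. We fix $g>0$ and assume throughout that
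\begin{equation}\label{eq:scaling}
 \rho=\vep^{-2}\,,\qquad\lambda=g\vep^2\,,\qquad\vep^{-6}\le L\le\exp(\vep^{-1/10})\,.
\end{equation}
All limits are taken as $\vep\to0$, uniformly in such $L$.

Write $\psi_x=\vep^{-1}\sqrt{1+\vep\nu_x}\,\rme^{\ci\vep\vartheta_x}$. Let $\nabla_j\vartheta_x=\vep^{-1}\arg(\psi_x^*\psi_{x+\hat\jmath})$, using the principal value, where $\hat\jmath$ is the $j$th unit vector. The mass constraint reads $\sum_x\nu_x=0$. Up to a constant, the energy is
\begin{align}
 H&=\frac g2\sum_x\nu_x^2+\vep^{-2}\sum_{x,j}U(\vep\nu_x,\vep\nu_{x+\hat\jmath},\vep\nabla_j\vartheta_x)\,,\label{eq:H}\\
 U(p,q,s)&=2+p+q-2\sqrt{(1+p)(1+q)}\cos s\nonumber\\
 &=\tfrac14(p-q)^2+s^2+(p+q)\bigl(\tfrac12s^2-\tfrac18(p-q)^2\bigr)+\cdots.\label{eq:U}
\end{align}
Equation \eqref{eq:nls} becomes $\dot\nu_x=\partial H/\partial\vartheta_x$ and $\dot\vartheta_x=-\partial H/\partial\nu_x-g/\vep$.

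The lattice and Bogoliubov dispersion relations are
\[
 \omega(k)=\sum_{j=1}^3(2-2\cos k_j)\,,\qquad E(k)=\sqrt{\omega(k)(\omega(k)+2g)}\,.
\]
For $k\ne0$ set $\hat\vartheta(k)=\omega(k)^{-1}\sum_j(\rme^{-\ci k_j}-1)\widehat{\nabla_j\vartheta}(k)$. We use labels $\xi=(k,\sigma)$ with $\sigma=\pm$, and write $\bar\xi=(-k,-\sigma)$ and $e=e_\xi=\sigma E(k)$. The \emph{phonon variables} are
\begin{equation}\label{eq:y}
 y_\xi=\tfrac12\sqrt{\omega(k)+2g}\;\hat\nu(k)+\ci\sigma\sqrt{\omega(k)}\;\hat\vartheta(k)\,,\qquad b_k=y_{k,+}\,,\qquad b_0=0\,.
\end{equation}
Then $y_\xi^*=y_{\bar\xi}$. If $\vartheta$ is single valued, Taylor expansion gives
\[
 H=\frac12\sum_\xi|y_\xi|^2+\frac{\vep}{6\sqrt V}\sum W(\xi_1,\xi_2,\xi_3)\,y_{\xi_1}y_{\xi_2}y_{\xi_3}
 +\frac{\vep^2}{24V}\sum Q(\xi_1,\ldots,\xi_4)\,y_{\xi_1}\cdots y_{\xi_4}+\cdots,
\]
where the wave numbers in each term sum to zero, and $W$ and $Q$ are symmetric and bounded. The equation of motion is $\dot y_\xi=-\ci e_\xi\,\partial H/\partial y_{\bar\xi}$. Thus $|b_k|^2$ is the harmonic energy of mode $k$. From \eqref{eq:U},
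\begin{equation}\label{eq:W}
 W=-\frac14\prod_{i=1}^3(\omega_i+2g)^{-1/2}\sum_{\rm cyclic}(\omega_2+\omega_3-\omega_1)\Bigl(1+\frac{e_2e_3}{\omega_2\omega_3}\Bigr)\,.
\end{equation}
This is real and invariant under $\xi_i\to\bar\xi_i$, $i=1,2,3$.

\subsection{Damping rate and collision operator}

Given $\xi$, let $\int_\xi=\sum_{\sigma_1,\sigma_2}\int_{\T^3}\rmd k_1$ denote integration over the pairs $(\xi_1,\xi_2)$ with $k_1+k_2=k$. Its lattice version is $\int_\xi^\Lambda$. Under these integrals,
\[
 W=W(\bar\xi,\xi_1,\xi_2)\,,\qquad\Omega=e_1+e_2-e\,,\qquad f_i=f(\sigma_ik_i)
\]
for a function $f$ on $\T^3$. For $r>0$ let $P_r(\Omega)=r/(r^2+\Omega^2)$, and define
\begin{align}
 \Gamma_r(\xi)&=\frac{e^2}2\int_\xi\frac{W^2}{r+\ci\Omega}
 +\frac{\ci e}2\Bigl(\sum_{\sigma_1}\int\rmd k_1\,Q(\bar\xi,\xi,\bar\xi_1,\xi_1)-\int_\xi W^2\Bigr)\,,\label{eq:Gamma}\\
 (\cC_rf)(k)&=e\int_\xi W^2P_r(\Omega)\bigl(ef(k)-e_1f_1-e_2f_2\bigr)\,,\qquad\xi=(k,+)\,.\label{eq:C}
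\end{align}
The last term of \eqref{eq:Gamma} is purely imaginary. We abbreviate $\Gamma_r(k)=\Gamma_r(k,+)$.

\begin{proposition}\label{th:limits}
As $r\to0$, $\Gamma_r$ converges in $L^2(\T^3)$ to a function $\Gamma$ with $\re\Gamma\ge0$. The operators $\cC_r-2\re\Gamma_r$ on $L^2(\T^3)$ converge in norm. The resulting operator $\cC$, which is $2\re\Gamma$ plus a bounded operator, is self-adjoint and non-negative. The trigonometric polynomials form a core for $\cC$.
\end{proposition}

The proof is given at the end of this section. In the customary notation, $\re\Gamma(k)=\frac\pi2E(k)^2\int_\xi W^2\delta(\Omega)$. The term with $\sigma_1=\sigma_2=+$ is the Beliaev rate, and the terms with $\sigma_1\ne\sigma_2$ form the Landau rate. Moreover,
\[
 \mean{f,\cC f}=\pi\int\rmd p\,\rmd q\;W^2\,\delta\bigl(E(p+q)-E(p)-E(q)\bigr)\,\bigl|(Ef)(p+q)-(Ef)(p)-(Ef)(q)\bigr|^2 .
\]
Thus $\partial_\tau f=-\cC f$ is the three-wave kinetic equation for the occupation number $(1+f)/E$, linearized around the Rayleigh--Jeans equilibrium $1/E$.

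These objects do not vanish, at least if $g<18$. On the set $e_1+e_2+e_3=0$, with $t_i=e_i/\omega_i$, formula \eqref{eq:W} reduces to
\[
 W=\frac g2\,(3-t_1t_2-t_2t_3-t_3t_1)\prod_i(\omega_i+2g)^{-1/2}\,.
\]
Since $E$ is a convex function of $1/|t|$ vanishing at zero, the numbers $1/|t_i|$ satisfy the triangle inequality on this set. Hence the bracket is at least $3$. Along the main diagonal, $E(k)=\sqrt{2g}\,|k|\,(1+(\frac1{4g}-\frac1{72})|k|^2+\cdots)$. For $g<18$ the Lipschitz function $p\mapsto E(p)+E(k-p)-E(k)$ therefore changes sign for an open set of $k$, and $\re\Gamma>0$ almost everywhere on that set. The resonances on a lattice are discussed further in \cite{TG}.

\subsection{Main results}

Expectations refer to the solution of \eqref{eq:nls} with initial distribution \eqref{eq:gibbs}, under the scaling \eqref{eq:scaling}. For $k\in\T^3$, let $[k]$ be the nearest point of $\Lambda^*$. The first result concerns the lifetime of a phonon.

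\begin{theorem}\label{th:damping}
Let $c_k(\tau)=\rme^{\ci E(k)t}\,\E[b_k(0)^*b_k(t)]$, where $t=\tau\vep^{-2}$. For every $g>0$ and $\tau_0<\infty$,
\[
 \int_{\T^3}\rmd k\,\sup_{0\le\tau\le\tau_0}\bigl|c_{[k]}(\tau)-\rme^{-\tau\Gamma(k)}\bigr|\longrightarrow0\,.
\]
\end{theorem}

The second result concerns the energy fluctuation field
\[
 \cN_t(f)=V^{-1/2}\sum_{k\ne0}f(k)\bigl(|b_k(t)|^2-\E|b_k|^2\bigr)\,.
\]

\begin{theorem}\label{th:kinetic}
For every $g>0$ and all continuous $f,f'$ on $\T^3$, uniformly for bounded $\tau\ge0$,
\[
 \E\bigl[\cN_0(f')^*\,\cN_{\tau\vep^{-2}}(f)\bigr]\longrightarrow\mean{f',\rme^{-\tau\cC}f}\,.
\]
\end{theorem}

The third result concerns the condensate itself. Let $\mathcal A$ be the event that $|\psi_x(t)|^2\ge\rho/2$ for all $x$ and all $0\le t\le\vep^{-3}$. On $\mathcal A$ each $\arg\psi_x(t)$ has a continuous branch. We define the phase gained by the condensate as
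\[
 \Theta(t)=V^{-1}\sum_x\bigl(\arg\psi_x(t)-\arg\psi_x(0)\bigr)\,.
\]

\begin{theorem}\label{th:phase}
For every $g>0$, the probability of $\mathcal A$ is at least $1-\rme^{-c/\vep^2}$ with some $c>0$, when $\vep$ is small. With $f_*=g/(\omega+2g)$ and any $\tau\ge0$,
\[
 V\,{\rm Var}\bigl(\Theta(\tau\vep^{-2})\bigm|\mathcal A\bigr)\longrightarrow\int_0^\tau\!\!\int_0^\tau\rmd\tau_1\rmd\tau_2\,\mean{f_*,\rme^{-|\tau_1-\tau_2|\cC}f_*}\,.
\]
\end{theorem}

This is the classical field version of the formula proposed in \cite{SCW}. The component of $f_*$ in the kernel of $\cC$ makes the variance grow like $\tau^2$. The contribution of the remaining component is $o(\tau^2)$ for large $\tau$.

\subsection{Two estimates on the dispersion relation}

Let $\cS$ be the algebra of functions $\theta(k,\sigma)$ which are smooth for $k\ne0$ and satisfy $|\partial^\beta\theta|\le C_\beta|k|^{-|\beta|}$ for all $\beta$. It contains $e$, as well as the coefficients which express $\hat\nu$ and $\widehat{\nabla_j\vartheta}$ in terms of $y$. Therefore $W$ and $Q$ are finite sums of products $\prod_i\theta_i(\xi_i)$ with $\theta_i\in\cS$.

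\begin{lemma}\label{th:disp}
There is $a\in(0,\frac25]$ such that for each $\theta\in\cS$, $\sigma=\pm$ and all $t\in\R$,
\[
 \sup_{x\in\Z^3}\Bigl|\int\rmd k\,\theta(k,\sigma)\,\rme^{\ci k\cdot x-\ci tE(k)}\Bigr|\le C_\theta(1+|t|)^{-1-a}\,.
\]
\end{lemma}

\begin{lemma}\label{th:sublevel}
There are $c_0,C_0,C>0$ such that, with $w=1+C_0E^2$, for all $\xi$, $\delta>0$ and $|\Delta|\le c_0E(k)$,
\begin{align}
 E(k)^2\int_\xi\cf{|\Omega+\Delta|\le\delta}&\le C\delta\,(1+\ln_+\delta^{-1})^2\,,\label{eq:sub1}\\
 E(k)^2\int_\xi\cf{|\Omega|\le\delta,\ w(k_1)+w(k_2)>w(k)}&\le C\delta\,.\label{eq:sub2}
\end{align}
\end{lemma}

Both are proved in Sec.~\ref{sec:osc}. The second bound says that the logarithms come only from decays which do not increase the total weight $w$.

We use the following conventions. We set
\[
 \ell=\ln\vep^{-1}\,,\qquad N=\lfloor\ell^{1/2}\rfloor\,,
\]
and $\Xi$ denotes any factor of the form $\ell^{CN}$. In particular $\Xi=\vep^{-o(1)}$, and $\Xi$ absorbs factorials of numbers up to $2N$. The letter $b$ denotes a positive constant which may decrease from line to line. Constants implicit in $\lesssim$ may depend on $g$, on test functions, and on the parameters $\zeta$ and $m$ of Sec.~\ref{sec:cascade}. The exponents in $\ell^C$ and $N^C$ do not depend on $\zeta$, $m$ or the test functions.

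We need lattice versions of the Lemmas. Set $p[\theta](x)=\sum_\sigma\int_{\Lambda^*}\rmd k\,\theta(\xi)\rme^{\ci k\cdot x}$. Replace $\theta\rme^{-\ci te}$ by a function which is constant on the cells of $\Lambda^*$. This causes an $L^1$ error $O((1+t)/L)$. For $|x_j|\le L/2$, the Fourier coefficient of the step function equals the lattice sum times a factor in $[(2/\pi)^3,1]$. Hence, for $\theta\in\cS$,
\begin{equation}\label{eq:displat}
 \norm{p[\theta\rme^{-\ci te}]}_\infty\lesssim(1+t)^{-1-a}\,,\qquad0\le t\le2\vep^{-5/2}\,.
\end{equation}
Every infinite time integral in which we use this has a factor $\rme^{-\vep^2t/2}$ or smaller. Times beyond $\vep^{-5/2}$ contribute less than any power of $\vep$, and we omit them.

Since $\Omega$ is Lipschitz, \eqref{eq:sub1} also holds on the lattice for $\delta\ge\vep^2$. A dyadic decomposition gives, for $\vep^2\le\eta\le1$ and all $\Delta\in\R$,
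\begin{equation}\label{eq:sublat}
 E(k)^2\int_\xi^\Lambda\frac1{\eta+|\Omega+\Delta|}\lesssim\ell^3+\frac{\Delta^2}\eta\,,\qquad
 \int_\xi^\Lambda\frac1{\eta+|\Omega|}\lesssim\frac{\ell^3}{E(k)^2+\eta}\,.
\end{equation}
(The first bound is trivial if $|\Delta|>c_0E(k)$.) The same bounds hold for $\int_\xi$.

\begin{proof}[Proof of Proposition \ref{th:limits}]
Write $(r+\ci\Omega)^{-1}=\int_0^\infty\rmd t\,\rme^{-rt-\ci t\Omega}$ and expand $W^2$ into products. Up to bounded factors, the time integrand of $\Gamma_r$ is the Fourier transform of a product of two kernels from Lemma \ref{th:disp}. Estimating one in $\ell^\infty$ and the other in $\ell^2$ shows that its $L^2$ norm is $O((1+t)^{-1-a})$. The time integrand of $\cC_r-2\re\Gamma_r$ consists of convolutions with $\theta\rme^{\pm\ci tE}$, composed with bounded multipliers and reflections. Its operator norm obeys the same bound. This proves the convergence. Symmetrizing in the three labels shows that $\cC_r$ is symmetric and non-negative. Finally, $\re\Gamma\in L^2$, so the trigonometric polynomials are a core for multiplication by $\re\Gamma$, and hence for $\cC$.
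\end{proof}

\section{Removal of the vortices}\label{sec:convex}

Let $\cH$ be the real Euclidean space of vectors $(y_\xi)_{k\ne0}$ with $y_\xi^*=y_{\bar\xi}$. Inverting \eqref{eq:y} gives a linear map
\[
 (Dy)_{x,j}=(\nu_x,\nu_{x+\hat\jmath},\nabla_j\vartheta_x)\in\R^3\,,
\]
which is bounded from $\cH$ to $\ell^2$, uniformly in $L$. We write $\norm y_*=\max_{x,j}|(Dy)_{x,j}|$.

Subtract from $U$ its quadratic part, and multiply the rest by a smooth radial cutoff which equals one on the ball of radius $\delta_0$ and vanishes outside twice that ball. Call the result $U_0$, and put $\Phi(v)=\vep^{-2}U_0(\vep v)$. Since $|\nabla^2\Phi|\le C\delta_0$, we can fix $\delta_0<\frac12$ so small that
\begin{equation}\label{eq:Htilde}
 \widetilde H(y)=\tfrac12|y|^2+\sum_{x,j}\Phi((Dy)_{x,j})\qquad\text{satisfies}\qquad\tfrac12\le\nabla^2\widetilde H\le2\,.
\end{equation}
Let $\mu\propto\rme^{-\widetilde H}\rmd y$. This measure is invariant under the flow $\dot y=J\nabla\widetilde H$, where $(Jy)_\xi=-\ci e_\xi y_\xi$. By translation invariance, $y$ has mean zero. By the Brascamp--Lieb inequality \cite{BL}, $\mu$ satisfies a Poincar\'e inequality with constant $2$, and each $(Dy)_{x,j}$ has Gaussian tails with a bounded variance. In particular, each fixed moment of $\norm y_*/\sqrt{\ln L}$ is bounded.

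\begin{lemma}\label{th:convex}
The measures $\mu_\rho$ and $\mu$ can be coupled so that the following holds outside an event of probability $\rme^{-c/\vep^2}$. For all $|t|\le\vep^{-3}$, the phonon variables of $\psi(t)$ equal the solution $y(t)$ of the modified flow, and $\vep\norm{y(t)}_*\le\delta_0$.
\end{lemma}

\begin{proof}
For $\delta\le\delta_0$ let $\cG_\delta$ be the set of configurations with a single valued $\vartheta$ and $\vep|(\nu_x,\nu_{x+\hat\jmath},\nabla_j\vartheta_x)|\le\delta$ on every edge. On this set the true and modified energies agree. Powers of $V/\vep$ will be absorbed into $\rme^{-c/\vep^2}$.

We first drop the mass constraint. For bounded $\gamma$, let $Z_\gamma(\cdot)$ be the unnormalized measure with weight $\rme^{-H-\gamma\sum\nu}$ in the variables $(\nu,\vartheta)$, modulo the global phase. Define $\widetilde Z_\gamma(\cdot)$ in the same way from the modified energy. We write $Z_\gamma$ and $\widetilde Z_\gamma$ for the total masses. By log-concavity, $\widetilde Z_\gamma(\cG_\delta^c)\le\rme^{-c/\vep^2}\widetilde Z_\gamma$.

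The measure $Z_\gamma(\cdot)$ has nearest neighbour interactions, so it is reflection positive in planes through sites. By the chessboard estimate \cite{FILS}, the probability that a given unit cube has an edge violating the bound $\delta$ is at most the $V$th root of the probability that all cubes do. In the latter case $H\ge cV\vep^{-2}$. Also $Z_\gamma\ge c^V$, and $\rme^{-H/4}$ has an integral at most $(C/\vep)^V$. Hence with probability $1-\rme^{-c/\vep^2}$ no edge violates the bound.

On that event the phase gradient has no curl, so it is a true gradient plus $2\pi n/(\vep L)$, with $n\in\Z^3$. The modified energy is uniformly convex and even in the phase gradient. By the Pr\'ekopa theorem \cite{BL}, the sector $n$ has weight at most $\rme^{-cL|n|^2/\vep^2}\widetilde Z_\gamma$. Together these bounds give
\begin{equation}\label{eq:gc}
 Z_\gamma(\cG_\delta^c)\le\rme^{-c/\vep^2}\widetilde Z_\gamma\,.
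\end{equation}

We now restore the constraint, using a superscript ${\rm can}$ for the measures with the factor $\delta(\sum\nu)$. Under $\widetilde Z_\gamma(\cdot)$ the variable $\sum\nu$ is log-concave. Its variance is comparable to $V$ by the two bounds on the Hessian, and its mean is $O(V)$ at $\gamma=0$. We can thus choose a bounded $\gamma$ for which the mean vanishes. The density at zero is then at least $cV^{-1/2}$, so $\widetilde Z_\gamma\le C\sqrt V\widetilde Z^{\rm can}$.

On the constraint surface $H\le C\vep^{-2}V^2$. The dilations $\psi\to(1+s)\psi$ with $0\le s\le\vep^2V^{-2}$ therefore change the weight and the volume element by bounded factors. They map $\cG_\delta^c$ into $\cG_{\delta/2}^c$. Integrating over $s$ and using \eqref{eq:gc} gives $Z^{\rm can}(\cG_\delta^c)\le\rme^{-c/\vep^2}\widetilde Z^{\rm can}$. Since the two canonical weights agree on $\cG_\delta$, the total variation distance between the laws of $y$ is at most $\rme^{-c/\vep^2}$.

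Finally, the modified equations are local and Lipschitz in $(\nu,\nabla\vartheta)$, so $\norm{y(t)}_*\le\rme^{C|t|}\norm{y(0)}_*$. Stationarity and a union bound over integer times show that $\vep\norm{y(t)}_*<\delta_0$ for all $|t|\le\vep^{-3}$, with the stated probability. The two flows then coincide.
\end{proof}

The Brascamp--Lieb inequality also gives ${\rm Var}(\vartheta_x-\vartheta_{x'})\le C\int_{\Lambda^*}\rmd k/\omega\le C$. Hence $\E|V^{-1}\sum_x\psi_x|^2=\rho(1-O(\vep^2))$, and the system is indeed condensed.

Under $\mu_\rho$, all observables in the main results are bounded by powers of $V/\vep$ (for $\Theta$, on the event $\mathcal A$). Under $\mu$ the same holds for their moments. It thus suffices to prove the three limits for the modified model. From now on $\E$ refers to $\mu$, $\norm\cdot_p$ is the norm of $L^p(\mu)$, and we write $H$ for $\widetilde H$.

\section{Wick polynomials and a bound for the resolvent}\label{sec:wick}

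\subsection{The Liouville operator on Wick polynomials}

We consider polynomials $F$ on $\cH$ of degree at most $2N$. They carry the Fock scalar product, in which $\norm1=1$ and $\partial_\xi=\partial/\partial y_\xi$ is the adjoint of multiplication by $y_\xi$. If $F$ is homogeneous of degree $n$, then $\norm{\nabla F}^2=n\norm F^2$. Polynomials may take values in a finite-dimensional Hilbert space, and tensors carry the Hilbert--Schmidt norm.

Let $\E_z$ denote expectation under $\mu$ tilted by $\rme^{z\cdot y}$. Define the Wick map $\cW$, and the Wick product with a vector field $G:\cH\to\cH$, by expanding the following identities in powers of $z$:
\[
 \cW\rme^{z\cdot y}=\frac{\rme^{z\cdot y}}{\E\,\rme^{z\cdot y}}\,,\qquad
 \wick{G,v\,\rme^{z\cdot y}}=v\cdot\bigl(G(y)-\E_zG\bigr)\,\cW\rme^{z\cdot y}\,,\quad v\in\cH\,.
\]
The map $\cW$ commutes with $\nabla$ and with lattice translations, and $(\cW^{-1}F)(y)=\E F(y+y')$, where the expectation is over $y'$. In particular $\E\,\cW F=F(0)$. The function $\wick{G,F}$ has mean zero, and
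\begin{equation}\label{eq:gradwick}
 \nabla\wick{G,F}=(\nabla G)^T\cW F+\wick{G,\nabla F}\,.
\end{equation}
Integration by parts gives $\E_z\nabla H=z$, and $z\cdot Jz=0$. The Liouville operator $\sL=J\nabla H\cdot\nabla$ and the operator $\nabla^*\nabla=-\nabla\cdot\nabla+\nabla H\cdot\nabla$ therefore satisfy
\begin{equation}\label{eq:exact}
 \sL\cW F=\wick{J\nabla H,\nabla F}\,,\qquad\nabla^*\nabla\,\cW F=\wick{\nabla H,\nabla F}\,.
\end{equation}

\begin{lemma}\label{th:wick}
For small $\vep$,
\begin{gather}
 \norm{\cW F}_4\le\Xi\norm F\,,\qquad\norm{\wick{G,F}}_2\le\Xi\,\bigl\Vert\norm{\nabla G}_{\rm op}\bigr\Vert_4\norm F\,,\label{eq:crude}\\
 \bigl|\E[(\cW F')^*\cW F]-\mean{F',F}\bigr|\le\vep^{1/2}\norm{F'}\norm F\,.\label{eq:iso}
\end{gather}
\end{lemma}

\begin{proof}
Applying the Poincar\'e inequality to $X$ and to $|X|^2$ gives $\norm{X-\E X}_p\le C\norm{\nabla X}_p$ for $p=2,4$, also for vector valued $X$. Iterating this yields the first bound in \eqref{eq:crude}. Iterating it with \eqref{eq:gradwick} yields the second.

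Now let $G=\nabla H-y$. Then $\norm{\nabla G}_{\rm op}\lesssim\vep\norm y_*$. If $F$ is homogeneous of degree $n\ge1$, then $\wick{y,\nabla F}=n\cW F$. So \eqref{eq:exact} and \eqref{eq:crude} give
\[
 n\,\E[(\cW F')^*\cW F]=\E[(\cW\nabla F')^*\cdot\cW\nabla F]+O\bigl(\Xi\vep\sqrt{\ln L}\bigr)\norm{F'}\norm F\,.
\]
The Fock product obeys this recursion without an error, and the two products agree if $n=0$. Induction on $n$ proves \eqref{eq:iso}.
\end{proof}

We write $W(v,v')$ and $Q(v,v',v'')$ for the vectors obtained by contracting the third and fourth derivative tensors, so that $\nabla H=y+\frac\vep2W(y,y)+\frac{\vep^2}6Q(y,y,y)+\cdots$. The symbol ${\bf1}$ in place of two arguments denotes their trace. An operator has \emph{symbol} $q(y,z)$ if it maps $\rme^{z\cdot y}$ to $q(y,z)\rme^{z\cdot y}$. Define operators by the following symbols:
\begin{gather*}
 L_0:\ z\cdot Jy\,,\qquad A_+:\ \tfrac12z\cdot JW(y,y)\,,\qquad A_-:\ z\cdot JW(y,z)\,,\\
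 B_1:\ \tfrac12z\cdot JQ(y,{\bf1})\,,\qquad B_+:\ \tfrac16z\cdot JQ(y,y,y)\,,\\
 B_c:\ \tfrac12z\cdot J\bigl[Q(y,y,z)+Q(y,z,z)-W(y,W(z,z))\bigr]\,.
\end{gather*}
Set $A=A_++A_-$ and $B=B_1+B_++B_c$. Because $W$ and $Q$ are local in $Dy$, they are bounded as maps between tensor powers of $\cH$, with at least one factor on each side. Hence $\norm A+\norm B\lesssim N^C$. Explicitly, $L_0=-\ci\sum_\xi e_\xi y_\xi\partial_\xi$, and with sums over $k_1+k_2=k$,
\begin{equation}\label{eq:A}
 A_+=\frac{-\ci}{2\sqrt V}\sum e\,W\,y_{\xi_1}y_{\xi_2}\partial_\xi\,,\qquad
 A_-=\frac{-\ci}{2\sqrt V}\sum(e+\Omega)\,W\,y_\xi\,\partial_{\xi_1}\partial_{\xi_2}\,.
\end{equation}

\begin{lemma}\label{th:generator}
If $F$ has degree at most $2N-2$, then
\[
 \norm{\sL\cW F-\cW(L_0+\vep A+\vep^2B)F}_2\lesssim\vep^{5/2}\norm F\,.
\]
\end{lemma}

\begin{proof}
Let $G_3$ be the cubic Taylor polynomial of $\nabla H$. The gradient of $\nabla H-G_3$ has operator norm $O(\vep^3\norm y_*^3)$. By \eqref{eq:crude} we may replace $\nabla H$ by $G_3$ in \eqref{eq:exact}. The operator $F\mapsto\cW^{-1}\wick{JG_3,\nabla F}$ has the symbol
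\begin{align*}
 z\cdot J\,\E_z[G_3(y+y')-G_3(y')]=z\cdot J\Bigl[&G_3(y)+\vep W(y,\E_zy')\\
 &+\tfrac{\vep^2}2Q(y,y,\E_zy')+\tfrac{\vep^2}2\E_zQ(y,y',y')\Bigr]\,.
\end{align*}
Put $G=\nabla H(y')-y'$ and $G'=G-\frac\vep2W(y',y')$. Integration by parts gives
\[
 \E_zy'=z-\E_zG\,,\qquad\E_z[y'\otimes y']={\bf1}+z\otimes z-\E_z[z\otimes G+G\otimes y']\,.
\]
The vector $W({\bf1})$ is translation invariant, and hence zero. Substitution produces the symbol of $L_0+\vep A+\vep^2B$, plus constant multiples of $z\cdot J\,\E_z$ applied to
\begin{gather*}
 \vep W(y,G')\,,\qquad\vep^2W(y,W(z,G))\,,\qquad\vep^2W(y,W(G,y'))\,,\\
 \vep^2Q(y,y,G)\,,\qquad\vep^2Q(y,z,G)\,,\qquad\vep^2Q(y,G,y')\,.
\end{gather*}

Each of these error symbols has the form $y^{\otimes j}\cdot\E_z[M(y')z^{\otimes i}]$, with a random linear map $M$ and $1\le i,j\le2$. The corresponding operator is
\[
 F\mapsto y^{\otimes j}\cdot\E\bigl[M(y')(\cW\nabla^iF)(y+y')\bigr]\,.
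\]
Expand in $y$, and use the Cauchy--Schwarz inequality and \eqref{eq:crude}. This shows that the operator has norm at most $\Xi\,\Vert\norm M_{\rm op}\Vert_2$.

To estimate $M$, note that inserting a vector $v$ into $W$ or $Q$ costs a factor $C\norm v_*$ in operator norm. The Fourier multiplier $DD^*$ has entries in $\cS$. It is a sum of $O(\ln L)$ dyadic pieces whose kernels are bounded in $\ell^1$. Therefore
\[
 \norm G_*\lesssim\vep\ln L\,\norm{y'}_*^2\,,\quad\norm{G'}_*\lesssim\vep^2\ln L\,\norm{y'}_*^3\,,\quad\norm{W(v,v')}_*\lesssim\ln L\,\norm v_*\norm{v'}_*\,.
\]
All errors are thus $O(\Xi\vep^3(\ln L)^{7/2})$, and this is $O(\vep^{5/2})$ by \eqref{eq:scaling}.
\end{proof}

\subsection{The a priori estimate}

Let $\sP$ be the total wave number, defined by the action of the lattice translations. On a monomial $y_{\xi_1}\cdots y_{\xi_n}$ it equals $\sum k_i$. It commutes with $\sL$, $\cW$, $A$ and $B$. We remove the free phonon frequency by setting
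\[
 \sK=\sL+\ci E(\sP)\,,\qquad R_s=(s-\sK)^{-1}\,,\qquad\Delta=\sum_ie_i-E(\sP)\,.
\]
Then $\sK$ is skew-adjoint on $L^2(\mu)$, and $L_0+\ci E(\sP)=-\ci\Delta$. For $\vep^2\le\eta\le1$ define
\[
 \norm F_{\pm,\eta}=\norm{(\eta+|\Delta|)^{\pm1/2}F}\,.
\]
We omit $\eta$ when it equals $\vep^2$. Note that $\norm F_{-,\eta}\le\eta^{-1/2}\norm F\le\eta^{-1}\norm F_{+,\eta}$.

A decay changes $\Delta$ to $\Delta+\Omega$, and
\begin{equation}\label{eq:key}
 (\eta+|\Delta|)(\eta+|\Delta+\Omega|)\ge\eta(\eta+|\Omega|)\,.
\end{equation}
Use this in \eqref{eq:A}, and sum over the two new labels by \eqref{eq:sublat}. Since symmetrization of a kernel does not increase its norm, we obtain
\begin{equation}\label{eq:Aplus}
 \norm{A_+F}_{-,\eta}\lesssim\ell^C\eta^{-1/2}\norm F_{+,\eta}\,.
\end{equation}
This remains true if any constant is added to $\Delta$. By duality it holds for $A_+^*$. By \eqref{eq:A}, $A_-+A_+^*$ is the commutator of $\Delta$ with an operator of norm $O(N^C)$. Since $\norm{\Delta F}\lesssim N^{1/2}\norm F_{+,\eta}$, it obeys \eqref{eq:Aplus} as well. Altogether,
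\begin{equation}\label{eq:sector}
 \norm{(\vep A+\vep^2B)F}_{-,\eta}\lesssim\ell^C\vep\,\eta^{-1/2}\norm F_{+,\eta}\,.
\end{equation}

\begin{proposition}\label{th:apriori}
If $s\ge\vep^2$ and $F$ has degree at most $N+2$, then $\norm{R_s\cW F}_2\lesssim\ell^C\vep^{-1}\norm F_-$.
\end{proposition}

\begin{proof}
Let $\beta_n(\eta)$ be the supremum of $\eta^{1/2}\norm{R_\eta\cW F}_2/\norm F_{-,\eta}$ over $F$ of degree at most $n$. By \eqref{eq:iso}, $\beta_n(1)\lesssim N^{1/2}$. For $\eta\le\eta'$ the spectral theorem gives
\[
 \norm{R_{\eta'}X}_2\le\norm{R_\eta X}_2\le(\eta'/\eta)\norm{R_{\eta'}X}_2\,,
\]
and $\norm F_{-,\eta'}\le\norm F_{-,\eta}$. Hence
\begin{equation}\label{eq:rescale}
 \beta_n(\eta)\le(\eta'/\eta)^{1/2}\beta_n(\eta')\,.
\end{equation}

Put $F'=(\eta+\ci\Delta)^{-1}F$, so that $\norm{F'}_{+,\eta}\le2\norm F_{-,\eta}$. By Lemma \ref{th:generator},
\[
 R_\eta\cW F=\cW F'+R_\eta\cW(\vep A+\vep^2B)F'+O(\vep^{5/2}\eta^{-1})\norm{F'}\,.
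\]
By \eqref{eq:sector}, there is $\eta_*=\ell^C\vep^2$ such that $\beta_n(\eta)\le C+(\eta_*/\eta)^{1/2}\beta_{n+2}(\eta)$.

Choose $\eta_j=\min(1,4\eta_*2^{2^j})$ for $j\ge0$. Then \eqref{eq:rescale} gives $\beta_n(\eta_j)\le C+\frac12\beta_{n+2}(\eta_{j+1})$. The sequence reaches $1$ in $O(\ln\ell)$ steps, so the degrees stay below $2N-2$. We conclude that $\beta_{N+2}(\eta_0)\lesssim N^{1/2}$. One more use of \eqref{eq:rescale} gives $\beta_{N+2}(\vep^2)\lesssim\ell^C$.
\end{proof}

\section{The phonon cascade}\label{sec:cascade}

Fix $\zeta\ge1$ and put
\[
 s=\zeta\vep^2\,,\qquad r=\vep^{a/40}\,.
\]
By \eqref{eq:sublat}, $|\Gamma_r|\lesssim\ell^3$. Differentiating \eqref{eq:Gamma} gives $|\nabla\Gamma_r|\lesssim r^{-2}$; the factor $e$ compensates for the singularity at $k=0$. Let $\tG$ be the convolution of $\Gamma_r$ with a smooth probability density on the scale $r^3$. Then
\[
 \re\tG\ge0\,,\qquad|\tG-\Gamma_r|\lesssim r\,,\qquad|\nabla\tG|\lesssim r^{-2}\,,\qquad|\nabla^2\tG|\lesssim r^{-5}\,.
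\]
On polynomials, $\tG$ acts as $\sum_\xi\tG(\xi)y_\xi\partial_\xi$, and likewise for $\Gamma_r$. Set $S_t(\xi)=\rme^{-t(\ci e+\vep^2\tG(\xi))}$. In three dimensions the $C^2$ norm of a function bounds the $\ell^1$ norm of its Fourier coefficients. So \eqref{eq:displat} yields, for $\theta\in\cS$,
\begin{equation}\label{eq:dampeddisp}
 \norm{p[\theta S_t]}_\infty\lesssim r^{-5}(1+\vep^2t)^2(1+t)^{-1-a}\,,\qquad\norm{p[\theta S_t]}_{\ell^2}\lesssim1\,.
\end{equation}

The cascade starts from one of two \emph{roots}, of degree $n_0=1$ or $n_0=2$. Each root has an associated polynomial $h$:
\begin{align}
 u_1&=V^{-1/2}\sum_ky_{k,+}\,,&h&=V^{-1/2}\sum_k(\zeta+\Gamma_r(k))\,y_{k,+}\,,\label{eq:root1}\\
 u_2&=V^{-1/2}\sum_kf(k)\,y_{k,+}y_{-k,-}\,,&h&=V^{-1/2}\sum_k(\zeta f+\cC_r'f)(k)\,y_{k,+}y_{-k,-}\,.\label{eq:root2}
\end{align}
Here $f$ is a trigonometric polynomial, and $\cC_r'$ is given by \eqref{eq:C} with the prefactor $e$ replaced by $e+\Omega$ inside the integral. In both cases $\Delta u_{n_0}=0$. We define
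\begin{equation}\label{eq:cascade}
 (s+\ci\Delta+\vep^2\tG)u_n=\vep A_+u_{n-1}\quad(n_0<n\le N)\,,\qquad u=\sum_{n=n_0}^Nu_n\,.
\end{equation}

\begin{proposition}\label{th:cascade}
There is $\zeta_0$, depending only on $g$, such that for each $\zeta\ge\zeta_0$ and both roots we have $\norm u\le\Xi$ and $\norm{\vep^2R_s\cW h-\cW u}_2\to0$.
\end{proposition}

The proof takes the rest of this section. It has four steps:
\begin{enumerate}
\item Obtain bounds on the cascade which lose a factor $\Xi$.
\item Show that two phonons can only merge right after being created together.
\item Show that $u_n$ is small for $n$ close to $N$.
\item Estimate the error in the resolvent equation.
\end{enumerate}

\medskip\noindent{\it (Step 1)} Let $\eta=\vep^2$. Since $\re\tG\ge0$ and $|\tG|\lesssim\ell^3$, we have $|s+\ci\Delta+\vep^2\tG|\gtrsim\ell^{-C}(\eta+|\Delta|)$. Let $U_n$ be the symmetric kernel of $u_n$, so that $\norm{u_n}^2=n!\sum|U_n|^2$. Put $M_n=\eta^{-1}(\eta+|\Delta|)|U_n|^2$. By \eqref{eq:key},
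\[
 M_{n+1}(\xi_1,\xi_2,\ldots)\le\ell^C\,{\rm Sym}\Bigl[\frac1V\sum_\sigma\frac{E(k)^2}{\eta+|\Omega|}\,M_n(\xi,\xi_3,\ldots)\Bigr]\,,\qquad k=k_1+k_2\,.
\]
We claim that $V\sum_{\xi_2,\ldots,\xi_n}M_n\le\ell^{Cn}/(E(k_1)^2+\eta)$. This holds for the root. In the induction step there are two kinds of terms. If the fixed label does not take part in the decay, we sum over the new pair by the first bound in \eqref{eq:sublat}. If it is one of the new labels, the factor $E(k)^2$ cancels the bound for the parent. We then use the second bound in \eqref{eq:sublat}, noting that $|\Omega|$ is symmetric in $\bar\xi,\xi_1,\xi_2$.

The claim implies
\begin{equation}\label{eq:step1}
 \vep^{-1}\norm{u_n}_++\norm{u_n}\le\ell^{Cn}\,,\qquad VE(k)^2\norm{\partial_\xi u_n}^2\le\Xi\,.
\end{equation}
Directly from \eqref{eq:cascade}, for $n>n_0$,
\begin{equation}\label{eq:onshell}
 \norm{\Delta u_n}\lesssim\vep\ell^C(\norm{u_{n-1}}+\norm{u_n})\le\vep\Xi\,.
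\end{equation}

Next let $\cM=L_0-\vep^2\tG+\vep A_+$, with terms of degree above $N$ discarded. We show that
\begin{equation}\label{eq:semigroup}
 \norm{\rme^{t\cM}}\le\Xi\,\rme^{\vep^2t/2}\,,\qquad t\ge0\,.
\end{equation}
The Dyson series in $A_+$ has at most $N$ terms, and its zeroth term is a contraction. For $j\ge1$, the $j$th term is
\[
 \frac1{2\pi}\int\rmd\alpha\,\rme^{(\vep^2/2+\ci\alpha)t}\,G_\alpha(\vep A_+G_\alpha)^j\,,\qquad G_\alpha=(\tfrac12\vep^2+\ci\alpha-L_0+\vep^2\tG)^{-1}\,.
\]
Use \eqref{eq:Aplus} with $\Delta$ replaced by $\alpha+\sum e_i$. The matrix element of $G_\alpha(\vep A_+G_\alpha)^j$ between $F'$ and $F$ is then at most $\Xi\norm{F'}_-\norm F_-$, in the shifted norms. The integral of $\norm F_-^2$ over $|\alpha|\le\ell$ is $O(\ell)\norm F^2$. For $|\alpha|>\ell$ we use $\norm{G_\alpha}\le2/|\alpha|$ instead. This proves \eqref{eq:semigroup}.

We also need a bound for operators which flip the sign of one label. Let $T=\sum_\xi c(\xi)y_{k,-\sigma}\partial_\xi$ with $|c(\xi)|\lesssim r^{-1}E(k)$. Each term changes $\Delta$ by $\pm2E(k)$. By \eqref{eq:key} and \eqref{eq:step1},
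\begin{equation}\label{eq:flip}
 \norm{Tu_n}_-\lesssim N^Cr^{-1}\vep^{-1}\norm{u_n}_+\le\Xi r^{-1}\,.
\end{equation}

\medskip\noindent{\it (Step 2)} For bounded $\theta$ define
\[
 \partial_x[\theta]=V^{-1/2}\sum_\xi\theta(\xi)\rme^{\ci k\cdot x}\partial_\xi\,,\qquad y_x[\theta]=V^{-1/2}\sum_\xi\theta(\xi)\rme^{-\ci k\cdot x}y_\xi\,.
\]
Their commutator is $[\partial_x[\theta],y_{x'}[\theta']]=p[\theta\theta'](x-x')$, and
\begin{equation}\label{eq:ca}
 \sum_x\norm{\partial_x[\theta]F}^2\lesssim N\norm F^2\,,\qquad\Bigl\Vert\sum_xy_x[\theta]F_x\Bigr\Vert^2\lesssim N\sum_x\norm{F_x}^2\,.
\end{equation}
The \emph{contact operator} with symbols $\theta_1,\theta_2$ maps $F$ to the function $CF(x)=\partial_x[\theta_1]\partial_x[\theta_2]F$. We give it the norm $(\sum_x\norm{CF(x)}^2)^{1/2}$. Its Fourier transform in $x$ is
\[
 CF(k)=V^{-1/2}\sum_{k_1+k_2=k}\theta_1(\xi_1)\theta_2(\xi_2)\,\partial_{\xi_1}\partial_{\xi_2}F\,.
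\]

\begin{lemma}\label{th:contact}
Let $\theta_1,\theta_2\in\cS$ and $t_1=\vep^{-1/4}$.
\begin{enumerate}
\item[(i)] For $n>n_0$ we have $\norm{Cu_n}\le\vep\Xi r^{-5}$. This remains true, uniformly in $x_0\in\Lambda$ and $0\le t'\le t_1$, if $\theta_1$ is multiplied by $\rme^{\ci k\cdot x_0}$ and $\theta_2$ by $S_{t'}$.
\item[(ii)] For $n_0<n<N$, and also for $n=n_0=1$, up to an error of norm $O(\vep^{1+b})$,
\[
 Cu_{n+1}(k)=\vep\sum_\sigma\Bigl(-\ci e\int_\xi\frac{W\,\theta_1(\xi_1)\theta_2(\xi_2)}{r+\ci\Omega}\Bigr)\partial_\xi u_n\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:cascade}, $(s-\ci E(\sP)-\cM)u$ is homogeneous of degree $n_0$. Apply $\partial_{\xi_1}\partial_{\xi_2}$ and commute it through $\cM$. The result is a linear equation for $\partial_{\xi_1}\partial_{\xi_2}u$ with the source $\vep[\partial_{\xi_1}\partial_{\xi_2},A_+]u$. If $n_0=2$ there is also a constant source, which produces exactly $\partial_{\xi_1}\partial_{\xi_2}u_2$. Solving the equation gives
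\begin{equation}\label{eq:pair}
 C(u-u_{n_0})(x)=\vep\int_0^\infty\rmd t\,\rme^{-st+\ci tE(\sP)}\,\rme^{t\cM}\,\bigl[\partial_x[\theta_1S_t]\partial_x[\theta_2S_t],A_+\bigr]u\,,
\end{equation}
in degrees up to $N-2$. Here $\sP$ includes the wave numbers of the removed pair, so $\rme^{\ci tE(\sP)}$ is a unitary multiplier.

The operator $A_+$ is a finite sum of terms $\sum_{x'}y_{x'}[\theta_3]y_{x'}[\theta_4]\partial_{x'}[e\theta_5]$, with symbols in $\cS$. The commutator applied to $u$ is therefore $I_t+I_t'$, where $I_t$ contains two contractions and $I_t'$ contains one. In Fourier space,
\[
 I_t(k)=\sum_\sigma\kappa_t(\xi)\partial_\xi u\,,\qquad\kappa_t(\xi)=-\ci e\int_\xi^\Lambda W\,(\theta_1S_t)(\xi_1)\,(\theta_2S_t)(\xi_2)\,.
\]
Up to bounded factors, $\kappa_t/e$ is a sum of Fourier transforms of products $p_tp_t'$ of two kernels from \eqref{eq:dampeddisp}. The second bound in \eqref{eq:step1} and the Plancherel theorem give
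\begin{equation}\label{eq:I}
 \norm{I_t}\le\Xi\max\norm{p_tp_t'}_{\ell^2}\le\Xi\max\norm{p_t}_\infty\,,
\end{equation}
where the maximum is over the finitely many kernels which occur.

The term $I_t'$ is a finite sum of expressions
\[
 \sum_{x'}p[\theta_1\theta_3S_t](x-x')\;y_{x'}[\theta_4]\,\partial_{x'}[e\theta_5]\,\partial_x[\theta_2S_t]\,u\,,
\]
and of those with $\theta_1$ and $\theta_2$ exchanged. By \eqref{eq:ca}, the squared norm of such an expression is at most a constant times
\begin{equation}\label{eq:II}
 N\sum_{x,x'}|p_t(x-x')|^2\,\norm{\partial_{x'}[e\theta_5]\partial_x[\theta_2S_t]u}^2\le\Xi\norm{p_t}_\infty^2\,.
\end{equation}
Insert these bounds, \eqref{eq:semigroup} and \eqref{eq:dampeddisp} into \eqref{eq:pair}. The time integral converges and gives (i). A factor $\rme^{\ci k\cdot x_0}$ only translates a kernel. A factor $S_{t'}$ only changes its time from $t$ to $t+t'$.

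For (ii), the same bounds show that the times $t>t_1$ contribute at most $\vep\Xi r^{-5}t_1^{-a}=\Xi\vep^{1+a/8}$. For $t\le t_1$ we replace $\rme^{-st}\rme^{t\cM}$ by $\rme^{tL_0}$, with a total error $\Xi\vep^2t_1^2$. After this, only $u_n$ contributes to $Cu_{n+1}$.

If $n=1$, it does not contribute to $I_t'$. If $n>n_0$, we estimate the left hand side of \eqref{eq:II} again. This time we sum over $x$ at fixed $x'-x$ by (i), and then use $\norm{p_t}_{\ell^2}\lesssim1$. Thus $I_t'$ contributes at most $\Xi\vep^2t_1r^{-5}$.

In $I_t$ we use the identity $\rme^{\ci tE(\sP)}\rme^{tL_0}\partial_\xi u_n=\rme^{\ci te}\partial_\xi\rme^{-\ci t\Delta}u_n$. We drop $\rme^{-\ci t\Delta}$ by \eqref{eq:onshell} and replace $S_t$ by $\rme^{-\ci te}$. The error is again $\Xi\vep^2t_1^2$. What remains is
\[
 \vep\sum_\sigma\int_0^{t_1}\rmd t\,\Bigl(-\ci e\int_\xi^\Lambda W\theta_1\theta_2\,\rme^{-\ci t\Omega}\Bigr)\partial_\xi u_n\,.
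\]
By the argument for \eqref{eq:I}, now with \eqref{eq:displat}, the integrand has norm at most $\Xi(1+t)^{-1-a}$. We may thus replace $\int_0^{t_1}\rmd t$ by $\int_0^\infty\rmd t\,\rme^{-rt}$, with an error $\vep\Xi r^a$. Finally, replacing the lattice sum by the integral changes the coefficient by $O(r^{-2}/L)$.
\end{proof}

\noindent{\it (Step 3)} Let $Y=\sum_\xi w(k)y_\xi\partial_\xi$, with $w$ from Lemma \ref{th:sublevel}. On polynomials of degree $n$ we have $n\le Y\le Cn$. Fix an integer $m\ge1$ and set
\[
 a_n=\mean{u_n,Y^mu_n}\,,\qquad l_n=\mean{u_n,Y^m\re\tG\,u_n}\ge0\,.
\]
Take the real part of the scalar product of \eqref{eq:cascade} with $Y^mu_{n+1}$. For $n_0<n<N$ this gives
\[
 \zeta a_{n+1}+l_{n+1}=\vep^{-1}\re\mean{A_+^*Y^mu_{n+1},u_n}\,.
\]
We have $\partial_{\xi_1}\partial_{\xi_2}Y^m=(Y+w(k_1)+w(k_2))^m\partial_{\xi_1}\partial_{\xi_2}$, and $w\in\cS$. After a binomial expansion, Lemma \ref{th:contact}(ii) applies to $A_+^*Y^mu_{n+1}$.

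The terms in which a label changes sign are of the type \eqref{eq:flip}, up to powers of $Y$. They contribute at most $\Xi r^{-1}\norm{u_n}_+=O(\vep^b)$. The other terms form a multiplication operator. We obtain $\zeta a_{n+1}+l_{n+1}=\mean{u_n,\mathcal Bu_n}+O(\vep^b)$, where on the monomial $y_{\xi^{1}}\cdots y_{\xi^{n}}$
\[
 \mathcal B=\sum_{i=1}^n\frac{E(k^{i})^2}2\int_{\xi^{i}}W^2P_r(\Omega)\,\bigl(Y+w(k_1)+w(k_2)-w(k^{i})\bigr)^m\,.
\]

If the last factor is replaced by $Y^m$, then $\mathcal B$ becomes $Y^m\re\Gamma_r$. The last factor exceeds $Y^m$ only where $w(k_1)+w(k_2)>w(k^{i})$, and then by at most $C_mY^{m-1}$. By \eqref{eq:sub2} and a dyadic decomposition of $P_r$, the integral of $E^2P_r$ over that set is bounded uniformly in $r$ and $\xi^i$. Since $n\le Y$, we find
\[
 \zeta a_{n+1}+l_{n+1}\le l_n+C_ma_n+O(\vep^b)\,,
\]
with $C_m$ depending only on $m$ and $g$.

By \eqref{eq:step1}, $a_{n_0+1}+l_{n_0+1}\lesssim\ell^C$. If $\zeta\ge C_m+1$, summation over $n$ gives $\sum_na_n\lesssim\ell^C$. Therefore
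\begin{equation}\label{eq:tail}
 \norm{u_{N-1}}+\norm{u_N}\lesssim\ell^CN^{-m/2}\lesssim\ell^{C-m/4}\,.
\end{equation}
Recall that the exponent $C$ does not depend on $m$.

\medskip\noindent{\it (Step 4)} Define the residual
\[
 F=(s+\ci\Delta-\vep A-\vep^2B)u-\vep^2h\,.
\]
By Lemma \ref{th:generator} and Proposition \ref{th:apriori},
\begin{equation}\label{eq:residual}
 \norm{\cW u-\vep^2R_s\cW h}_2\lesssim\ell^C\vep^{-1}\norm F_-+\Xi\vep^{1/2}\,.
\end{equation}
We show that
\begin{equation}\label{eq:goal}
 \norm F_-\lesssim\vep^{1+b}+\vep\ell^C(\norm{u_{N-1}}+\norm{u_N})\,.
\end{equation}
Terms of Fock norm $O(\vep^{2+b})$ are admissible, since $\norm\cdot_-\le\vep^{-1}\norm\cdot$.

{\it The terms $B_c$ and $B_+$.} The operator $B_c$ is a sum of contact operators, each followed by an operator of norm $O(N^C)$. By Lemma \ref{th:contact}(i), $\vep^2B_c(u-u_{n_0})$ is admissible. Both $B_c$ and $A_-$ annihilate the roots. For $n_0=2$ this is because they contain the factor $e_1+e_2$, which vanishes on $y_{k,+}y_{-k,-}$.

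For $B_+$, consider the normalized sum of $P_\delta(\alpha+e_1+e_2+e_3)$ over $k_1+k_2+k_3=k$. Its time representation involves $\sum_x|p_tp_t'p_t''|\lesssim(1+t)^{-1-a}$. So it is bounded uniformly in $k$, $\alpha$ and $\delta\ge\vep^2$. Summing over dyadic $\delta$ gives $\norm{B_+u}_-\lesssim\ell^C\norm u$, and $\vep^2B_+u$ is admissible.

{\it Degrees $n_0<n<N$.} By \eqref{eq:cascade}, the remaining part of $F$ in degree $n$ is
\[
 -\vep^2\tG u_n-\vep A_-u_{n+1}-\vep^2B_1u_n\,.
\]
Apply Lemma \ref{th:contact}(ii) to $A_-u_{n+1}$. The terms which flip a sign, including those in $B_1$, are admissible by \eqref{eq:flip}. The diagonal part of $\vep A_-u_{n+1}+\vep^2B_1u_n$ acts on each label by $\vep^2$ times
\[
 -\frac e2\int_\xi\frac{(e+\Omega)W^2}{r+\ci\Omega}-\frac{\ci e}2\sum_{\sigma_1}\int_{\Lambda^*}\rmd k_1\,Q(\bar\xi,\xi,\bar\xi_1,\xi_1)=-\Gamma_r(\xi)+O(r^{1/2}\ell^3)\,.
\]
Here we used $\Omega/(r+\ci\Omega)=-\ci+\ci r/(r+\ci\Omega)$ and \eqref{eq:sublat}. This cancels the term with $\tG$, up to an admissible error.

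{\it Degree $n_0$.} If $n_0=1$, the same computation gives $su_1+\vep^2\Gamma_ru_1=\vep^2h$, up to admissible terms.

If $n_0=2$, the diagonal part of $B_1$ annihilates $u_2$, and its other part obeys \eqref{eq:flip}. From \eqref{eq:A} and \eqref{eq:cascade},
\[
 u_3=\frac{\ci\vep}{6V}\sum_{k_1+k_2+k_3=0}\Bigl(\sum_ie_if_i\Bigr)W(\xi_1,\xi_2,\xi_3)\int_0^\infty\rmd t\,\rme^{-st}\prod_{i=1}^3S_t(\xi_i)y_{\xi_i}\,.
\]
In $A_-u_3$, two labels are summed with the third fixed. The norm of the time integrand is again bounded by $\norm{p_tp_t'}_{\ell^2}$. As in the proof of Lemma \ref{th:contact}(ii), we cut at $t_1$, remove the damping, insert $\rme^{-rt}$ and pass to the integral. Up to an admissible error,
\[
 \vep A_-u_3=\frac{\vep^2}{2\sqrt V}\sum_{\xi,\sigma'}y_\xi y_{\bar\xi'}\int_\xi\frac{(e_1+e_2)WW'\,\bigl(e_1f_1+e_2f_2-e'f(\sigma'k)\bigr)}{r+\ci\Omega'}\,,
\]
where primes refer to $\xi'=(k,\sigma')$.

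On the terms with $\sigma'=-\sigma$ we have $|\Delta|=2E(k)$. Their norm $\norm\cdot_-$ is $O(\vep^2r^{-1})$, because $1/E$ is integrable. For $\sigma'=\sigma$, the labels $\xi$ and $\bar\xi$ give the same monomial. Adding their coefficients turns $(r+\ci\Omega)^{-1}$ into $2P_r(\Omega)$, so the result is $-\vep^2V^{-1/2}\sum_k(\cC_r'f)(k)y_{k,+}y_{-k,-}$. Hence $su_2-\vep A_-u_3=\vep^2h$, up to admissible terms.

{\it Degrees $N$ and $N+1$.} The remaining terms are $-\vep^2(\tG+B_1)u_N$ and $-\vep A_+u_N$. The first clearly satisfies \eqref{eq:goal}. For the second, the first bound in \eqref{eq:sublat} gives
\[
 \norm{A_+u_N}_-\lesssim\ell^C\bigl(\norm{u_N}+\vep^{-1}\norm{\Delta u_N}\bigr)\,,
\]
and we apply \eqref{eq:onshell}. This proves \eqref{eq:goal}.

Now combine \eqref{eq:tail}, \eqref{eq:residual} and \eqref{eq:goal}. Choose $m$ so large that the total power of $\ell$ is negative, and set $\zeta_0=C_m+1$. This proves Proposition \ref{th:cascade}.\qed

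\section{Proof of the main results, Theorems \ref{th:damping}--\ref{th:phase}}\label{sec:proofs}

By Proposition \ref{th:cascade} and \eqref{eq:iso}, for $\zeta\ge\zeta_0$,
\begin{equation}\label{eq:matrix}
 \vep^2\,\E\bigl[(\cW h')^*R_s\cW h\bigr]=\mean{h',u_{n_0}}+o(1)\,,
\end{equation}
uniformly over homogeneous $h'$ of degree $n_0$ with a bounded norm.

We pass from large $\zeta$ to all times by the following observation. Let $c_j$ and $c$ be continuous positive definite functions on $\R$, with $c_j(0)\to c(0)$. Suppose that their Laplace transforms on $[0,\infty)$ converge at all rational $\zeta\ge\zeta_0$. Then $c_j\to c$ locally uniformly. Indeed, these transforms are the Stieltjes transforms of the spectral measures. By analytic continuation, every vague limit of the measures is the spectral measure of $c$. Since the total masses converge, the convergence is weak, and this implies the claim.

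\begin{proof}[Proof of Theorem \ref{th:damping}]
The function $c_k$ is positive definite, and $c_k(0)\to1$ uniformly in $k\ne0$ by \eqref{eq:iso}. Its Laplace transform is $\hat c_k(\zeta)=\vep^2\E[b_k^*R_sb_k]$. Use \eqref{eq:matrix} with the root \eqref{eq:root1} and $h'=V^{-1/2}\sum_k\theta(k)y_{k,+}$, where $|\theta|\le1$ is arbitrary. Different wave numbers are orthogonal, so
\[
 \int_{\Lambda^*}\rmd k\,\bigl|(\zeta+\Gamma_r(k))\hat c_k(\zeta)-1\bigr|\longrightarrow0\,.
\]
Also $\Gamma_r([k])\to\Gamma(k)$ in $L^2$, by Proposition \ref{th:limits} and the Lipschitz bound on $\Gamma_r$.

Every sequence of parameters thus has a subsequence along which, for almost every $k$, $\hat c_{[k]}(\zeta)\to(\zeta+\Gamma(k))^{-1}$ at all rational $\zeta\ge\zeta_0$. The limit is the transform of $\rme^{-|\tau|\re\Gamma-\ci\tau\,{\rm Im}\,\Gamma}$, which is positive definite. The above observation and dominated convergence complete the proof.
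\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kinetic}]
Abbreviate $\cN=\cN_0$. We have $\cN(f)=\cW V^{-1/2}\sum_kf(k)y_{k,+}y_{-k,-}$, so $\norm{\cN(f)}_2^2=(1+o(1))\int_{\Lambda^*}|f|^2$. On these functions $\sP=0$ and $\sK=\sL$.

Fix a continuous $f_0$, $\zeta\ge\zeta_0$ and $\delta>0$. By Proposition \ref{th:limits}, there is a trigonometric polynomial $f$ with $\norm{(\zeta+\cC)f-f_0}\le\delta$. The function $\Omega P_r(\Omega)$ is bounded and tends to zero pointwise. Hence $\cC_r'f\to\cC f$ in $L^2$. The gradient of $\cC'_rf$ is $O(r^{-2}/|k|)$, so the convergence also holds for $(\cC_r'f)([k])$. Thus the polynomial $h$ in \eqref{eq:root2} satisfies $\limsup\norm{\cW h-\cN(f_0)}_2\le\delta$.

Since $\norm{\vep^2R_s}\le1$, formula \eqref{eq:matrix} gives
\[
 \vep^2\E[\cN(f_0)^*R_s\cN(f_0)]=\mean{f_0,(\zeta+\cC)^{-1}f_0}+O(\delta)+o(1)\,.
\]
Let $\delta\to0$ and apply the observation with $c(\tau)=\mean{f_0,\rme^{-|\tau|\cC}f_0}$. Polarization gives the result for two test functions.
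\end{proof}

\begin{proof}[Proof of Theorem \ref{th:phase}]
The bound on the probability of $\mathcal A$ follows from Lemma \ref{th:convex}. By the equation of motion, \eqref{eq:U} and $\sum\nu=0$,
\[
 \sqrt V\,\dot\Theta=-g\sqrt V-\frac{\vep^2}{\sqrt V}\sum_{x,j}\Bigl((\nabla_j\vartheta_x)^2-\tfrac14(\nabla_j\nu_x)^2+\Phi_1((Dy)_{x,j})\Bigr)\,,
\]
where $|\nabla\Phi_1(v)|\lesssim\vep|v|^2$. By the Poincar\'e inequality, the variance of $V^{-1/2}\sum\Phi_1$ is $O(\vep^2)$. Inserting \eqref{eq:y} into the quadratic part gives
\[
 \sqrt V\,(\dot\Theta-\E\dot\Theta)=-\vep^2\bigl(\cN(f_*)+\cW F\bigr)+O(\vep^3)\quad\text{in }L^2(\mu)\,.
\]
Here $F=V^{-1/2}\sum_\xi c(\xi)y_{k,\sigma}y_{-k,\sigma}$ with a bounded $c$.

The part of $F$ with $|k|\le\delta$ has norm $O(\delta^{3/2})$. The rest equals $L_0F'$ with $\norm{F'}\lesssim1/\delta$. By Lemma \ref{th:generator}, its image under $\cW$ is the time derivative $\sL\cW F'$, up to $O(\vep/\delta)$. So $\vep^2$ times the integral of $\cW F$ over a time $\tau\vep^{-2}$ tends to zero in $L^2$. The claim now follows from Theorem \ref{th:kinetic} and stationarity.
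\end{proof}

\section{Proof of the estimates on the dispersion relation, Lemmas \ref{th:disp} and \ref{th:sublevel}}\label{sec:osc}

Write $E=\cE(\omega)$, where $\cE(u)=\sqrt{u^2+2gu}$. Then $\cE'>1$ and $\cE''=-g^2/\cE^3<0$. We use the standard estimates for oscillatory integrals in \cite[Ch.~VIII]{Stein}. For the Bessel functions we use the uniform bounds $|J_n(z)|\lesssim(1+|z|)^{-1/3}$ and $|J_n(z)|\lesssim|z^2-n^2|^{-1/4}$. In this section $u$ and $v$ are real variables.

\begin{proof}[Proof of Lemma \ref{th:disp}]
By conjugation it suffices to treat the phase $k\cdot x+tE(k)$ with $t\ge2$. Split $\theta$ smoothly at $|k|\approx\kappa$, where $\kappa$ is small.

On a dyadic shell $|k|\approx\kappa'\le\kappa$, the rescaled function $E(\kappa'k)/\kappa'$ is close to $\sqrt{2g}\,|k|$ with all derivatives. Its Hessian has rank at least two, so the shell contributes $O(\kappa'^3(\kappa't)^{-1})$. All shells together contribute $O(\kappa^2/t)$.

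The Fourier coefficients of the outer part of $\theta$ have $\ell^1$ norm $O(\kappa^{-C})$. Choose a smooth $\chi$ supported in $(c\kappa^2,13)$, with $\chi(\omega)=1$ on the support of that part and derivatives bounded by powers of $1/\kappa$. It suffices to prove, for some $a'>0$, that
\begin{equation}\label{eq:outer}
 I=\int\rmd k\,\chi(\omega)\,\rme^{\ci t\cE(\omega)+\ci k\cdot x}=O(\kappa^{-C}t^{-1-a'})\,,
\end{equation}
since we can then take $\kappa$ to be a small negative power of $t$.

Write $\chi(u)\rme^{\ci t\cE(u)}=\int\rmd s\,\rme^{\ci su}G(s)$. Stationary phase gives
\[
 G(t\alpha)=t^{-1/2}A(\alpha)\rme^{\ci t\phi(\alpha)}+O\bigl(\kappa^{-C}t^{-3/2}(1+\alpha^2)^{-1}\bigr)\,.
\]
Here $\phi'(\alpha)=-u(\alpha)$, where $\cE'(u(\alpha))=\alpha$. The amplitude $A$ is supported in $1<\alpha\lesssim1/\kappa$, and $\norm A_{C^1}\lesssim\kappa^{-C}$. The $k$-integral of $\rme^{\ci s\omega+\ci k\cdot x}$ is $\rme^{6\ci s}\prod_jJ_{|x_j|}(2s)$, up to a constant phase. The error term thus contributes $O(\kappa^{-C}t^{-3/2}\ln t)$ to $I$, and the main term is
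\[
 t^{1/2}\int\rmd\alpha\,A(\alpha)\,\rme^{\ci t(\phi(\alpha)+6\alpha)}\prod_{j=1}^3J_{|x_j|}(2t\alpha)\,.
\]

Put $v_j=|x_j|/(2t)$. Then $|J_{|x_j|}(2t\alpha)|\lesssim t^{-1/2}|\alpha-v_j|^{-1/4}$. By H\"older's inequality, any set of $\alpha$ of measure $\delta$ contributes at most $\kappa^{-C}t^{-1}\delta^{1/4}$. We use this to remove the set where $|\alpha-v_j|\le\delta$ for some $j$.

If $\alpha<v_j-\delta$ for some $j$, that Bessel integral has no stationary point, and the contribution is $O((\delta\kappa)^{-C}t^{-3/2})$. If $\alpha>\max v_j+\delta$, we apply stationary phase to all three Bessel integrals, with an error of the same size. We are left with eight integrals $t^{-1}\int\rmd\alpha\,\tilde A\,\rme^{\ci t\Psi}$, where
\[
 |\tilde A|\lesssim\kappa^{-C}\prod_j|\alpha-v_j|^{-1/4}\,,\qquad\Psi'=6-u(\alpha)+2\sum_j\pm\sqrt{1-v_j^2/\alpha^2}\,.
\]
The total variation of $\tilde A$ is $O((\delta\kappa)^{-C})$.

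Now $\alpha^{-2}=1-g^2/(u+g)^2$. The product of $(u+g)\Psi'$ over the eight choices of signs is therefore a monic polynomial in $u$ of degree $16$. All eight factors are bounded. So the set where $|\Psi'|\le\delta$ has measure $O(\delta^{1/16})$ in $u$, and $O(\kappa^{-C}\delta^{1/16})$ in $\alpha$. The function $\Psi'$ is algebraic of bounded degree. The complement thus consists of boundedly many intervals on which $\Psi'$ is monotone, and we integrate by parts on each. Altogether,
\[
 |I|\lesssim\kappa^{-C}\bigl(t^{-1}\delta^{1/64}+\delta^{-C}t^{-3/2}\ln t\bigr)\,.
\]
Taking $\delta$ to be a small negative power of $t$ proves \eqref{eq:outer}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{th:sublevel}]
We may take $\sigma=+$. Both bounds are trivial for $\delta\ge c|k|$, so assume $\delta\le c|k|$ with a small $c$. Put $p=k_1$, $u=\omega(p)$, $v=\omega(k-p)$, and $e'=E(k)-\Delta\asymp|k|$. We must estimate the measure of
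\[
 \Sigma=\{p:\ |\sigma_1\cE(u)+\sigma_2\cE(v)-e'|\le\delta\}\,.
\]
This set is empty if $\sigma_1=\sigma_2=-$. With $k\in[-\pi,\pi]^3$ and $q=p-k/2$,
\begin{equation}\label{eq:uv}
 u+v=12-4\sum_j\cos\tfrac{k_j}2\cos q_j\,,\qquad u-v=4\sum_j\sin\tfrac{k_j}2\sin q_j\,.
\end{equation}
We fix a small $\kappa$, and afterwards choose $c$ and $c_0$ small. In the first two cases below we prove the bound $O(\delta/|k|)$. In the third we prove it with the logarithmic factor.

{\it Case 1: $|p|\le\kappa$, or symmetrically $|k-p|\le\kappa$.} A uniformly convex function on a bounded convex planar set maps Lebesgue measure to a measure with bounded density. This follows from polar coordinates around its minimum. We use this fact to show that $(u,v)$ has a joint density $O(1/|k|)$. Since $\cE'>1$, that gives the required bound.

If $|k|\le\frac12$, use the coordinates $\sin q_j$. By \eqref{eq:uv}, $u-v$ is then linear with a gradient comparable to $|k|$, and $u+v$ is uniformly convex. So the density bound holds.

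If $|k|>\frac12$ and $|\nabla E(k)|\ge\frac12\sqrt{2g}$, use $v$ as one of the coordinates. For small $\kappa$, its level surfaces are graphs of bounded curvature, on which $u=|p|^2+O(|p|^4)$ is uniformly convex. The density bound holds again.

If $|k|>\frac12$ and $|\nabla E(k)|<\frac12\sqrt{2g}$, the radial derivative in $p$ of $\sigma_1E(p)+\sigma_2E(k-p)$ is bounded away from zero. The measure is then $O(\delta)$ directly.

In the remaining two cases $|p|,|k-p|\ge\kappa$. Set $X=12-u-v$ and $X'=(u-v)/|k|$. By \eqref{eq:uv}, the law of $(X,X')$ has the characteristic function
\[
 \prod_{j=1}^3J_0(R_j(z))\,,\qquad R_j(z)=\sqrt{A_j^2z_1^2+B_j^2z_2^2}\,,\quad A_j=4\cos\tfrac{k_j}2\,,\quad B_j=\frac{4\sin\frac{k_j}2}{|k|}\,.
\]
We have $|A_j|+|B_j|\gtrsim1$ for each $j$, and $\sum B_j^2\gtrsim1$.

Let $\varphi(x)=\sqrt{x^2+g^2}-g$ be the inverse of $\cE$. On $\Sigma$, the point $(X,X')$ lies within $\delta'=C\delta/|k|$ of an arc. The arc is given by $(u,v)=(\varphi(e'+x),\varphi(x))$ for the signs $(+,-)$, and by $(u,v)=(\varphi(e'-x),\varphi(x))$ for $(+,+)$. The arguments of $\varphi$ range over compact subsets of $(0,\infty)$. Choose a smooth non-negative measure $\varsigma$ on a slightly longer arc, with density at least one on the original arc. Choose also a non-negative Schwartz function $\chi$ which is at least one on the ball of radius $2$, with $\hat\chi$ compactly supported. Majorizing the neighbourhood of the arc by a convolution gives
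\begin{equation}\label{eq:fourier}
 |\Sigma|\lesssim\delta'\,\Bigl|\int_{\R^2}\rmd z\,\hat\varsigma(z)\,\hat\chi(\delta'z)\prod_jJ_0(R_j(z))\Bigr|\,.
\end{equation}

{\it Case 2: signs $(+,-)$, or symmetrically $(-,+)$.} The arc is
\[
 X=12-\varphi(x+e')-\varphi(x)\,,\qquad X'=\frac{e'}{|k|}\int_0^1\rmd s\,\varphi'(x+se')\,.
\]
The parameters $A_j$, $B_j$, $|k|$ and $e'/|k|$ range over a compact set, in which we include the limit $|k|=0$. The arc depends analytically on them, and it extends to all $x>0$. Its slope is
\[
 -\frac{\rmd X'}{\rmd X}=\frac1{|k|}\tanh\frac{\ln\varphi'(x+e')-\ln\varphi'(x)}2\,.
\]
The function $(\ln\varphi')'=g^2/(x(x^2+g^2))$ is positive and has a negative derivative. Hence the slope is positive and has a negative derivative for all $x>0$, also at $|k|=0$. So the curvature does not vanish, and the normals of the compact arc stay away from both axes.

Outside a cone around these normals, $\hat\varsigma$ decays rapidly. Inside the cone $R_j\asymp|z|$, and stationary phase applies to all four oscillating factors in \eqref{eq:fourier}. Up to an integrable error $O(|z|^{-3})$, the integrand is a sum of terms
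\[
 A(z/|z|)\,|z|^{-2}\,\rme^{\ci\Psi(z)}\,\hat\chi(\delta'z)\,,\qquad\Psi=\pm\Psi_0+\sum_j\pm R_j\,,
\]
with $A$ bounded. Here $\Psi_0(z)=z\cdot(X,X')$, evaluated at the point of the arc with normal $z$. The function $\Psi$ is homogeneous of degree one. The radial integral over $|z|\ge1$ is therefore $O(1+\ln_+|\Psi(z/|z|)|^{-1})$.

For no value of the parameters does $\Psi$ vanish identically. If it did, analytic continuation along the whole curve $x>0$ would show that $|X|=|\partial\Psi_0/\partial z_1|\le\sum|\nabla R_j|$ stays bounded. But $X\to-\infty$ as $x\to\infty$. By compactness and analyticity, the zeros of $\Psi$ in the angle have uniformly bounded order. So the logarithm has a uniformly bounded angular integral, and $|\Sigma|\lesssim\delta'$.

{\it Case 3: signs $(+,+)$.} Now $|k|\gtrsim1$, and the arc has non-vanishing curvature since $\varphi',\varphi''>0$. Thus $|\hat\varsigma(z)|\lesssim(1+|z|)^{-1/2}$.

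Near $k=(\pi,\pi,\pi)$ the set is empty. Indeed, $u+v$ and $\omega(k)$ are both close to $12$ there, whereas $\cE(u)+\cE(v)-\cE(u+v)$ is bounded below by strict concavity. For other $k$ we have $\sum A_j^2\gtrsim1$. Then for every $z$, one of the $R_j$ is comparable to $|z|$, and all of them are at least $c\min(|z_1|,|z_2|)$. The integrand in \eqref{eq:fourier} is therefore bounded by
\[
 C(1+|z|)^{-1}\bigl(1+\min(|z_1|,|z_2|)\bigr)^{-1}\,.
\]
Integrating over $|z|\lesssim1/\delta'$ gives $|\Sigma|\lesssim\delta(1+\ln_+\delta^{-1})^2$. This proves \eqref{eq:sub1}.

Finally, in Case 3 with $\Delta=0$ we have $E(k)=E(p)+E(k-p)+O(\delta)$. Hence
\[
 w(p)+w(k-p)-w(k)=1-C_0\bigl(2E(p)E(k-p)+O(\delta)\bigr)\,,
\]
which is negative if $c$ is small and $C_0$ is large. So only Cases 1 and 2 contribute to \eqref{eq:sub2}, and they have no logarithm.
\end{proof}

\end{document}
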